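\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{innercustom}{\customname}
\providecommand{\customname}{}
\newenvironment{customthm}[1]{\renewcommand\customname{Theorem}\renewcommand\theinnercustom{#1}\innercustom}{\endinnercustom}
\newenvironment{customcor}[1]{\renewcommand\customname{Corollary}\renewcommand\theinnercustom{#1}\innercustom}{\endinnercustom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\op}{\mathrm{op}}
\newcommand{\N}{\mathbb{N}}
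\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bone}{b_{1}^{(2)}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cent}{Z}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vN}{N}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\reg}{r}
\DeclareMathOperator{\cc}{c}
\DeclareMathOperator{\free}{F}

\begin{document}

\setlist{noitemsep}

\title[$\ell^{2}$-Betti numbers and continuous rings]{The first $\ell^{2}$-Betti number as an invariant of \\ continuous rings and their unit groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first $\ell^{2}$-Betti number of a countable sofic ICC group is determined by the continuous ring that the group generates in its algebra of affiliated operators, and that this invariant scales quadratically under passage to corners. If the ring is non-discrete, then the number is even determined by its abstract unit group. Over an arbitrary field, we construct a one-parameter family of non-discrete irreducible, continuous rings with pairwise non-isomorphic unit groups. For positive finite parameters, these rings are not isomorphic to any of their proper corners. In particular, the continuous-ring analogues of the free group factors are pairwise non-isomorphic.
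\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Von Neumann's continuous rings~\cite{VonNeumannBook} are the algebraic counterparts of finite von Neumann algebras. An irreducible, continuous ring $R$ is complete for the metric given by its unique rank function $\rk \colon R \to [0,1]$. If this metric is not discrete, then a great deal is known about the unit group $\GL(R)$. Schneider~\cite{SchneiderGeometric} proved that it is path-connected, locally path-connected, bounded, and topologically simple modulo its center. It is in fact simple modulo its center~\cite{SchneiderSimple}, has automatic continuity~\cite{BernardSchneider}, and admits no non-trivial continuous unitary representation~\cite{SchneiderThom}. All of this holds for every such $R$. The present article is concerned with the complementary problem of telling these rings and groups apart.

Much of the earlier work on this problem consists of uniqueness theorems. For a skew field $D$, the rank completion $\M_{\infty}(D)$ of a tower of matrix rings over $D$ does not depend on the tower and is isomorphic to all of its non-zero corners (see~\cite{Halperin68,AraClaramunt,Jiang}). The main source of non-isomorphism results has been operator algebra theory: the ring of operators affiliated with a $\mathrm{II}_{1}$ factor determines the factor up to real $\ast$-isomorphism~\cite{Mori,AyupovKudaybergenov}. Those rings have center $\C$ and are not separable in the rank metric.

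Our first result concerns the continuous rings generated by groups. Let $K \in \{\Q,\C\}$ and let $G$ be a countable \emph{ICC} group, that is, a non-trivial group all of whose non-trivial conjugacy classes are infinite. Denote by $\U(G)$ the ring of operators affiliated with the group von Neumann algebra $\vN(G)$. Following Linnell and Schick~\cite{LinnellSchick} and Elek~\cite{Elek}, let $\cc_{K}(G)$ be the rank closure of the smallest $\ast$-regular subring of $\U(G)$ containing $K[G]$. This is an irreducible, continuous ring. It is non-discrete if $G$ has finite subgroups of unbounded order, and it is Linnell's skew field if $G$ is torsion-free and satisfies the Atiyah conjecture. For amenable $H \ne 1$, Elek~\cite{Elek} studied the lamplighter groups $\mathbb{Z}/2\mathbb{Z} \wr H$ and found that the infinite ones all give the same ring $\M_{\infty}(\C)$. We show that, nevertheless, $\cc_{K}(G)$ remembers the first $\ell^{2}$-Betti number $\bone(G)$.

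\begin{customthm}{A}[Theorem~\ref{theorem:invariance}] Let $K \in \{\Q,\C\}$, let $G$ and $H$ be countable sofic ICC groups, and let $e \in \cc_{K}(G)$ and $f \in \cc_{K}(H)$ be non-zero idempotents. If the rings $e\cc_{K}(G)e$ and $f\cc_{K}(H)f$ are isomorphic, then
\[
	\frac{\bone(G)}{\rk(e)^{2}} \, = \, \frac{\bone(H)}{\rk(f)^{2}} .
\]
In particular, $\cc_{K}(G) \cong \cc_{K}(H)$ implies $\bone(G) = \bone(H)$. \end{customthm}

The isomorphism is not assumed to respect the involutions, the traces, or the scalars. Theorem~A is a ring-theoretic counterpart, in degree one, of Gaboriau's theorem on the invariance of $\ell^{2}$-Betti numbers under orbit equivalence~\cite{Gaboriau}. Connes and Shlyakhtenko~\cite{ConnesShlyakhtenko} introduced $L^{2}$-Betti numbers of tracial algebras with a view to such a theorem for $\vN(G)$. For von Neumann algebras the statement is false, according to the recently announced isomorphism of all non-abelian free group factors~\cite{OpenAI}. The following consequence of Theorem~A makes the contrast explicit.

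\begin{customcor}{A}[Corollary~\ref{corollary:groups}] Let $K \in \{\Q,\C\}$. \begin{enumerate}
	\item If $G$ is a countable sofic ICC group with $0<\bone(G)<\infty$, then $\cc_{K}(G)$ is not isomorphic to any of its proper corners.
	\item For $2 \leq n \leq \infty$, let $G_{n}$ be the free product of $n$ copies of $\bigoplus_{\N}\mathbb{Z}/2\mathbb{Z}$, so that $\vN(G_{n})$ is the free group factor on $n$ generators. The non-discrete irreducible, continuous rings $\cc_{K}(G_{n})$ are pairwise non-isomorphic.
\end{enumerate} \end{customcor}

Our second result shows that these phenomena occur over every field. We modify von Neumann's construction of $\M_{\infty}(K)$ by using free skew fields as coefficients and replacing each variable by a generic $2\times 2$ matrix at every step.

\begin{customthm}{B}[Proposition~\ref{proposition:free.ring}, Theorem~\ref{theorem:free}] For every field $K$ there are non-discrete irreducible, continuous rings $\free_{K}(t)$ $(t \in [0,\infty])$ with center $K$, separable if $K$ is countable, such that $\free_{K}(0) = \M_{\infty}(K)$ and
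\[
	e\free_{K}(s)e \, \cong \, \free_{K}(t) \quad \Longrightarrow \quad t \, = \, s/\rk(e)^{2}
\]
for all $s,t \in [0,\infty]$ and all non-zero idempotents $e \in \free_{K}(s)$. \end{customthm}

The scaling law is that of the interpolated free group factors~\cite{Dykema,Radulescu}, with $t+1$ in the role of the number of generators. For $0<t<\infty$, it follows that $\free_{K}(t) \not\cong \M_{2}(\free_{K}(t))$. Continuous rings with this property can be obtained from Popa's factors with trivial fundamental group~\cite{Popa}, but we know of no earlier example that is separable or has positive characteristic.

Our third result transfers the invariant to unit groups.

\begin{customthm}{C}[Theorem~\ref{theorem:units}] \begin{enumerate}
	\item Let $K \in \{\Q,\C\}$ and let $G,H$ be countable sofic ICC groups such that $\cc_{K}(G)$ and $\cc_{K}(H)$ are non-discrete. If $\GL(\cc_{K}(G))$ and $\GL(\cc_{K}(H))$ are isomorphic as abstract groups, then $\bone(G) = \bone(H)$.
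	\item For every field $K$, the groups $\GL(\free_{K}(t))$ $(t \in [0,\infty])$ are pairwise non-isomorphic.
	\item Every dense subgroup of $\GL(\free_{K}(t))$ requires at least $t+1$ generators. For any countable ICC group $G$ with $\cc_{K}(G)$ non-discrete, every dense subgroup of $\GL(\cc_{K}(G))$ requires at least $\bone(G)+1$ generators.
\end{enumerate} \end{customthm}

For a finite field $K$, the Polish group $\GL(\free_{K}(0))$ of Carderi and Thom~\cite{CarderiThom} thus lies in a continuum of pairwise non-isomorphic Polish groups, each having all the properties established in~\cite{SchneiderGeometric}, and one of them is not topologically finitely generated. Item~(3) parallels the bound by cost for the number of topological generators of a full group (see~\cite{LeMaitre}).

The invariant behind all three theorems is the dimension of the first Hochschild cohomology of $R$ with coefficients in a continuous ring receiving $R \otimes R^{\op}$. This follows the pattern of~\cite{ConnesShlyakhtenko} and of Thom~\cite{Thom}, who exploited the rank continuity of derivations. For free skew fields, counting derivations is a classical way to recover the number of generators (see~\cite{CohnSkew}). For von Neumann algebras, see~\cite{PopaVaes} for the vanishing of the continuous version of this cohomology and~\cite{HKSY} for recent work on the algebraic one.

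Theorem~A rests on two further steps. First, every cocycle $G \to \vN(G)$ gives rise to a derivation defined on all of $\cc_{K}(G)$. Here we combine the approximation of $\ell^{2}$-cocycles by coboundaries of bounded functions, as in Mineyev and Shlyakhtenko~\cite{MineyevShlyakhtenko}, with a commutator argument that goes back to Linnell~\cite{Linnell} and was developed by Mai, Speicher and Yin~\cite{MSY}. Second, the rank function on $\cc_{K}(G) \otimes \cc_{K}(G)^{\op}$ is determined by the abstract algebra $\cc_{K}(G)$. We deduce this from Jaikin-Zapirain's approximation theorem~\cite{Jaikin}, in a way related to the treatment of twisted $\ell^{2}$-Betti numbers in~\cite{BoschheidgenJaikin}. Soficity enters only through that theorem. We do not know whether Theorem~A holds for non-sofic groups or for the higher $\ell^{2}$-Betti numbers.

The article proceeds as follows. Section~\ref{section:rings} gathers the required dimension theory, and Section~\ref{section:derivations} introduces the invariant. Section~\ref{section:zigzags} provides extension results for rank functions, homomorphisms and derivations. We compute the invariant for $\cc_{K}(G)$ in Section~\ref{section:groups} and prove Theorem~A in Section~\ref{section:invariance}. Sections~\ref{section:free} and~\ref{section:units} contain the proofs of Theorems~B and~C.

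\section{Continuous rings and dimension}\label{section:rings}

In this preliminary section we fix terminology and prove a lemma on dimensions of modules of homomorphisms. Rings, subrings and homomorphisms are unital, corners $eRe$ excepted. Unadorned tensor products are taken over the ground field $K$.

A \emph{Sylvester rank function} on a ring $B$ is a map $\rho$ from the rectangular matrices over $B$ to $[0,\infty)$ such that $\rho(0)=0$, $\rho(1)=1$, and
\[
	\rho(XY) \leq \min\{\rho(X),\rho(Y)\}, \qquad \rho\begin{pmatrix} X & Z \\ 0 & Y \end{pmatrix} \geq \rho \begin{pmatrix} X & 0 \\ 0 & Y \end{pmatrix} = \rho(X)+\rho(Y)
\]
whenever the sizes fit. Such a function is subadditive and unchanged by multiplication with invertible matrices. Sylvester rank functions pull back along homomorphisms.

\begin{remark}\label{remark:facts} We use the following standard facts; see~\cite{VonNeumannBook}, \cite[Chapters~16 and~19]{Goodearl}, and~\cite[Section~3]{SchneiderGeometric}. \begin{enumerate}
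	\item\label{facts.1} A pseudo-rank function on a regular ring extends uniquely to a Sylvester rank function, and to an additive dimension function on finitely generated projective modules. The rank of a matrix is the dimension of its column space and of its row space.
	\item\label{facts.2} The completion of a regular ring with respect to a rank function is a continuous ring. It is irreducible if and only if its center is a field.
	\item\label{facts.3} An irreducible, continuous ring $R$ is simple, self-injective on both sides, and complete with respect to its unique pseudo-rank function $\rk = \rk_{R}$. By uniqueness, homomorphisms between irreducible, continuous rings preserve the ranks of matrices. If $R$ is non-discrete, then it has a family of $n \times n$ matrix units for every $n \geq 1$.
	\item\label{facts.4} The class of irreducible, continuous rings is closed under opposites, matrix rings, metric ultraproducts $\prod_{i \to \F}R_{i}$, and non-zero corners. The corner $eRe$ has center $\cent(R)e$ and rank function $\rk_{R}/\rk_{R}(e)$.
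	\item\label{facts.5} If $R$ is irreducible and continuous, then the finitely generated submodules of $R^{q}$ are direct summands and form a complete lattice whose meets are intersections. On this lattice, dimension preserves directed joins and meets.
\end{enumerate} \end{remark}

For an arbitrary module $N$ over an irreducible, continuous ring, let $\dim N \in [0,\infty]$ be the supremum of the dimensions of its finitely generated projective submodules. By Remark~\ref{remark:facts}(\ref{facts.5}), L\"uck's theorem~\cite[Theorem~6.7]{Lueck} applies, so $\dim$ is additive on short exact sequences. The next lemma is close to Li's results on extended rank functions~\cite{Li}.

\begin{lem}\label{lemma:dimension} Let $B \to S$ be a homomorphism from a ring to an irreducible, continuous ring, let $\rho$ be the pull-back of $\rk_{S}$, and let $N$ be a left $B$-module generated by a set $N_{0}$. The dimension of the right $S$-module $\Hom_{B}(N,S)$ equals
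\begin{equation}\label{eq:dimension}
	\sup \bigl\{ \rk \bigl( \phi_{j}(x_{i}) \bigr)_{i,j} \bigm| x_{1},\ldots,x_{q} \in N_{0}, \ \phi_{1},\ldots,\phi_{p} \in \Hom_{B}(N,S) \bigr\} ,
\end{equation}
and it depends only on $B$, $N$ and $\rho$. \end{lem}

\begin{proof} The submodule generated by $\phi_{1},\ldots,\phi_{p}$ is the quotient of $S^{p}$ by the intersection of the kernels of the matrices $(\phi_{j}(x_{i}))_{i,j}$, where $x$ ranges over the finite tuples from $N_{0}$. These kernels form a downward directed family. By Remark~\ref{remark:facts}(\ref{facts.5}), the quotient is projective, and its dimension is the supremum of the ranks of those matrices. This proves the first assertion. For the second, it therefore suffices to fix $x \in N^{q}$ and to express the dimension of
\[
	V \, \defeq \, \{ (\phi(x_{i}))_{i} \mid \phi \in \Hom_{B}(N,S) \} \, \subseteq \, S^{q}
\]
in terms of $\rho$.

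Consider all pairs $(y,Q)$, where $y \in N^{l}$ is a column whose first $q$ entries form $x$ and $Q$ is a matrix over $B$ with $Qy=0$. With $P \defeq (1_{q} \ \ 0)$, put
\[
	V(y,Q) \, \defeq \, \{ Pw \mid w \in S^{l}, \ Qw = 0 \} .
\]
These finitely generated modules contain $V$ and form a downward directed family, and $\dim V(y,Q) = \rho\binom{Q}{P} - \rho(Q)$. Let $v$ belong to all of them. If $\sum_{i} s_{i} \otimes x_{i} = 0$ in $S \otimes_{B} N$, then this identity follows from finitely many relations of $N$. That is, $(s \ \ 0) = tQ$ for some pair $(y,Q)$ and some row $t$ over $S$. Writing $v = Pw$ with $Qw=0$, we get $\sum_{i} s_{i}v_{i} = tQw = 0$. Hence $1 \otimes x_{i} \mapsto v_{i}$ defines an $S$-linear map on a submodule of $S \otimes_{B} N$. By self-injectivity it extends to $S \otimes_{B} N$, so $v \in V$. Thus $V = \bigcap V(y,Q)$, and Remark~\ref{remark:facts}(\ref{facts.5}) gives $\dim V = \inf_{(y,Q)} \bigl( \rho\binom{Q}{P} - \rho(Q) \bigr)$. \end{proof}

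\section{Derivations}\label{section:derivations}

This section introduces our invariant and determines its behavior under passage to corners. Throughout, $K$ is a field and $R$ is an irreducible, continuous $K$-algebra.

\begin{definition} A \emph{coefficient ring} for $R$ is an irreducible, continuous $K$-algebra $S$ together with a $K$-algebra homomorphism $\pi \colon R \otimes R^{\op} \to S$. We regard $S$ as an $R$-bimodule via
\[
	a \cdot s \cdot b \, \defeq \, \pi(a \otimes b)s \qquad (a,b \in R, \ s \in S) .
\]
For a subalgebra $A \leq R$, let $\Der(A,S)$ be the set of $K$-linear derivations $A \to S$, let $H^{0}(A,S) \defeq \{ s \in S \mid \forall a \in A \colon a\cdot s = s \cdot a \}$, and let $H^{1}(A,S)$ be the quotient of $\Der(A,S)$ by the inner derivations. These are right $S$-modules. We define
\[
	\beta(R,S) \, \defeq \, \dim H^{1}(R,S) .
\] \end{definition}

By additivity of dimension,
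\begin{equation}\label{eq:euler}
	\beta(R,S) \, = \, \dim \Der(R,S) - 1 + \dim H^{0}(R,S) .
\end{equation}
If $\Omega_{A}$ denotes the kernel of the multiplication map $A \otimes A \to A$, then $\Der(A,S) \cong \Hom_{A \otimes A^{\op}}(\Omega_{A},S)$. As $\Omega_{A}$ is generated by the elements $a \otimes 1 - 1 \otimes a$, Lemma~\ref{lemma:dimension} gives
\begin{equation}\label{eq:der}
	\dim \Der(A,S) \, = \, \sup \bigl\{ \rk \bigl( \delta_{j}(a_{i}) \bigr)_{i,j} \bigm| a_{1},\ldots,a_{q} \in A, \ \delta_{1},\ldots,\delta_{p} \in \Der(A,S) \bigr\} .
\end{equation}

\begin{lem}\label{lemma:basic} Let $S$ be a coefficient ring for $R$. \begin{enumerate}
	\item\label{basic.1} The number $\beta(R,S)$ depends only on the Sylvester rank function ${\rk_{S}} \circ \pi$ on $R \otimes R^{\op}$.
	\item\label{basic.2} $\rk \pi(e \otimes f) = \rk(e)\rk(f)$ for all idempotents $e,f \in R$.
	\item\label{basic.3} If $A \leq R$ is a dense regular subalgebra, then every $\delta \in \Der(A,S)$ is continuous, and restriction is an isomorphism $\Der(R,S) \to \Der(A,S)$.
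	\item\label{basic.4} If $\M_{n}(K) \cong A \leq R$, then $\dim H^{0}(A,S) = n^{-2}$ and $H^{1}(A,S) = 0$. In particular, $\dim H^{0}(R,S) = 0$ if $R$ is non-discrete.
\end{enumerate} \end{lem}

\begin{proof} (\ref{basic.1}) Apply~\eqref{eq:euler}, and Lemma~\ref{lemma:dimension} to the $R \otimes R^{\op}$-modules $\Omega_{R}$ and $R$.

(\ref{basic.2}) We have $\rk \pi(1 \otimes f) = \rk(f)$ by Remark~\ref{remark:facts}(\ref{facts.3}). If $f \ne 0$, then $a \mapsto \rk\pi(a \otimes f)/\rk(f)$ is a pseudo-rank function on $R$, hence equal to $\rk_{R}$.

(\ref{basic.3}) Given $a \in A$, choose $b \in A$ with $aba=a$ and put $e \defeq ab$. Then
\[
	\delta(a) \, = \, \delta(ea) \, = \, \pi(1 \otimes a)\delta(e) + \pi(e \otimes 1)\delta(a) ,
\]
so $\rk \delta(a) \leq 2\rk(a)$. Since $S$ is complete, $\delta$ extends to a derivation of $R$. The extension is unique, because the same estimate applies with $A = R$.

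(\ref{basic.4}) Let $(e_{ij})$ be matrix units spanning $A$. The map $s \mapsto \sum_{i} e_{i1} \cdot s \cdot e_{1i}$ is an isomorphism from $\pi(e_{11} \otimes e_{11})S$ onto $H^{0}(A,S)$, with inverse $s \mapsto e_{11} \cdot s \cdot e_{11}$. Now use~(\ref{basic.2}). All derivations of the separable algebra $A$ are inner. \end{proof}

\begin{prop}\label{proposition:corner} Let $S$ be a coefficient ring for $R$, let $e \in R$ be a non-zero idempotent, and let $E \defeq \pi(e \otimes e)$. Then $ESE$ is a coefficient ring for $eRe$, and
\[
	\beta(eRe,ESE) \, = \, \beta(R,S)/\rk(e)^{2} .
\] \end{prop}

\begin{proof} By Lemma~\ref{lemma:basic}(\ref{basic.2}), we have $\rk(E) = \rk(e)^{2} > 0$. The restriction of $\pi$ makes $ESE$ a coefficient ring for $eRe$. As $R$ is simple, the idempotent $e \otimes e$ generates $R \otimes R^{\op}$ as a two-sided ideal. So $N \mapsto eNe$ is an equivalence from $R \otimes R^{\op}$-modules to $eRe \otimes (eRe)^{\op}$-modules. It sends $R$ to $eRe$ and $S$ to $ES$. Since $H^{1}(R,S) = \Ext^{1}_{R \otimes R^{\op}}(R,S)$, we obtain $H^{1}(R,S) \cong H^{1}(eRe,ES)$ as right $S$-modules, and therefore
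\[
	H^{1}(R,S)E \, \cong \, H^{1}(eRe,ESE) .
\]
As $S$ is simple, $N \mapsto NE$ is an equivalence from right $S$-modules to right $ESE$-modules. It sends $ES$ to $ESE$, so by uniqueness of the rank function it divides dimensions by $\rk(E)$. \end{proof}

\section{Zigzags}\label{section:zigzags}

In order to pass from a group algebra to its regular closure, we use the matrix description of dominions due to Silver~\cite{Silver} and Mazet~\cite{Mazet}.

\begin{definition} Let $A$ be a subring of a ring $B$. A \emph{zigzag} is a triple $(\alpha,X,\gamma)$ of a row $\alpha$ over $B$, a matrix $X$ over $A$, and a column $\gamma$ over $B$, such that $u \defeq \alpha X$ and $v \defeq X\gamma$ have entries in $A$. We call $(u,X,v)$ its \emph{data} and $\alpha X \gamma = u\gamma = \alpha v$ its \emph{value}. The set of all values is denoted by $\Dom(A,B)$. \end{definition}

The value depends only on the data. Each $a \in A$ is the value of $(1,a,1)$. If two zigzags $(\alpha,X,\gamma)$ and $(\alpha',X',\gamma')$ have values $r$ and $r'$, then $r \pm r'$ and $rr'$ are the values of
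\begin{equation}\label{eq:operations}
	\left( (\alpha \ \ {\pm\alpha'}), \begin{pmatrix} X & 0 \\ 0 & X' \end{pmatrix}, \begin{pmatrix} \gamma \\ \gamma' \end{pmatrix} \right)
	\quad \text{and} \quad
	\left( (\alpha \ \ r\alpha'), \begin{pmatrix} X & -vu' \\ 0 & X' \end{pmatrix}, \begin{pmatrix} \gamma r' \\ \gamma' \end{pmatrix} \right) .
\end{equation}
The row and column in the data are $(u \ \ {\pm u'})$ and $\binom{v}{v'}$ in the first case, and $(u \ \ 0)$ and $\binom{0}{v'}$ in the second. So $\Dom(A,B)$ is a subring, and the operations can be carried out on the data alone. By~\cite{Silver,Mazet}, we have $\Dom(A,B) = B$ if the inclusion $A \to B$ is an epimorphism of rings.

The first two items of the next lemma are variants of results in~\cite[Section~6]{Jaikin} and~\cite{Li}.

\begin{lem}\label{lemma:zigzag} Let $A$ be a subring of $B$ with $\Dom(A,B) = B$. \begin{enumerate}
	\item\label{zigzag.1} A Sylvester rank function on $B$ is determined by its restriction to $A$.
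	\item\label{zigzag.2} Let $\rho$ be a Sylvester rank function on $B$, and let $\phi \colon A \to S$ be a homomorphism to an irreducible, continuous ring such that ${\rk_{S}} \circ \phi = \rho$ on matrices over $A$. Then $\phi$ extends uniquely to a homomorphism $B \to S$, and the extension preserves ranks.
	\item\label{zigzag.3} Let $N$ be a $B$-bimodule. A derivation $\delta \colon A \to N$ has at most one extension to a derivation of $B$. An extension exists provided that
	\begin{equation}\label{eq:first.order}
		\alpha X = 0, \quad X\gamma = 0 \quad \Longrightarrow \quad \alpha \cdot \delta(X) \cdot \gamma = 0
	\end{equation}
	for every matrix $X$ over $A$, every row $\alpha$ over $B$, and every column $\gamma$ over~$B$. Here $\delta$ is applied entrywise.
\end{enumerate} \end{lem}

\begin{proof} (\ref{zigzag.1}) Taking the direct sum of zigzags for its entries, we can write any matrix $Y$ over $B$ as $Y = \alpha X\gamma$, where now $\alpha$ and $\gamma$ are matrices over $B$, and $X$, $u \defeq \alpha X$, $v \defeq X\gamma$ are matrices over $A$. Then
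\[
	\begin{pmatrix} 1 & 0 \\ -\alpha & 1 \end{pmatrix} \begin{pmatrix} X & v \\ u & 0 \end{pmatrix} \begin{pmatrix} 1 & -\gamma \\ 0 & 1 \end{pmatrix} \, = \, \begin{pmatrix} X & 0 \\ 0 & -Y \end{pmatrix} ,
\]
so every Sylvester rank function $\rho$ on $B$ satisfies
\begin{equation}\label{eq:schur}
	\rho(Y) \, = \, \rho\begin{pmatrix} X & v \\ u & 0 \end{pmatrix} - \rho(X) .
\end{equation}

(\ref{zigzag.2}) Let $(u,X,v)$ be the data of a zigzag with value $r$. The matrices $\binom{X}{u}$ and $(X \ \ v)$ have the same rank as $X$, and this carries over to their images under $\phi$. Since non-zero finitely generated projective $S$-modules have positive dimension, $\phi(u)$ lies in the row space and $\phi(v)$ in the column space of $\phi(X)$. So $(\phi(u),\phi(X),\phi(v))$ is the data of a zigzag in $S$. By~\eqref{eq:schur}, its value $\tilde{r}$ has rank $\rho(r)$. In particular, $r=0$ implies $\tilde{r}=0$. In view of~\eqref{eq:operations}, it follows that $r \mapsto \tilde{r}$ is a well-defined homomorphism extending $\phi$. It preserves ranks by~(\ref{zigzag.1}). Any extension of $\phi$ maps zigzags to zigzags, which gives uniqueness.

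(\ref{zigzag.3}) To a zigzag $z = (\alpha,X,\gamma)$ with data $(u,X,v)$ and value $r$, assign
\[
	\partial z \, \defeq \, \delta(u) \cdot \gamma + \alpha \cdot \delta(v) - \alpha \cdot \delta(X) \cdot \gamma .
\]
The Leibniz rule, applied to $r = u\gamma$ and $v = X\gamma$, shows that any extension of $\delta$ sends $r$ to $\partial z$. This proves uniqueness.

Now assume~\eqref{eq:first.order}. If $r=0$, then the row $(-\alpha \ \ 1)$ and the column $\binom{-\gamma}{1}$ annihilate $Z \defeq \left(\begin{smallmatrix} X & v \\ u & 0 \end{smallmatrix}\right)$, whence
\[
	\partial z \, = \, -(-\alpha \ \ 1) \cdot \delta(Z) \cdot \tbinom{-\gamma}{1} \, = \, 0 .
\]
On the first zigzag in~\eqref{eq:operations}, $\partial$ takes the value $\partial z \pm \partial z'$. Therefore, $r \mapsto \partial z$ is a well-defined additive map, and it extends $\delta$. On the second zigzag in~\eqref{eq:operations}, $\partial$ takes the value
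\[
	\delta(u)\cdot\gamma r' + r\alpha'\cdot\delta(v') - \alpha\cdot\delta(X)\cdot\gamma r' + \alpha\cdot\delta(vu')\cdot\gamma' - r\alpha'\cdot\delta(X')\cdot\gamma' .
\]
As $\alpha\cdot\delta(vu')\cdot\gamma' = \alpha\cdot\delta(v)\cdot r' + r\cdot\delta(u')\cdot\gamma'$, this equals $\partial z \cdot r' + r \cdot \partial z'$. \end{proof}

\section{The continuous ring of a group}\label{section:groups}

We now compute the invariant of Section~\ref{section:derivations} for the rings $\cc_{K}(G)$. In this section and the next, $K \in \{\Q,\C\}$. No soficity is needed yet.

Let $G$ be a countable ICC group. The ring $\U(G)$ is irreducible and continuous, and the centralizer of $G$ in $\U(G)$ is $\C$ (see~\cite[Chapter~8]{Lueck} and~\cite{Thom} for background). We write $\rk_{G}$ for its rank function. There is a smallest $\ast$-regular subring $\reg_{K}(G)$ of $\U(G)$ containing $K[G]$~\cite{LinnellSchick}, and the inclusion $K[G] \to \reg_{K}(G)$ is an epimorphism~\cite[Proposition~6.1]{Jaikin}. Hence
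\begin{equation}\label{eq:dominion}
	\Dom(K[G],\reg_{K}(G)) \, = \, \reg_{K}(G) .
\end{equation}
The rank closure $\cc_{K}(G)$ of $\reg_{K}(G)$ is a continuous ring. Its center is a regular subring of $\C$, thus a field, so $\cc_{K}(G)$ is irreducible. Note that $\cc_{K}(G)^{\op} = \cc_{K}(G^{\op}) \cong \cc_{K}(G)$.

If $H$ is another countable ICC group, then $\U(G)$ and $\U(H)$ embed into $\U(G \times H)$ with commuting images. In particular, $\U(G \times G^{\op})$ is a $\U(G)$-bimodule and a coefficient ring for $\cc_{K}(G)$. The group embedding $g \mapsto (g,g^{-1})$ induces an embedding
\[
	\kappa \colon \, \U(G) \, \longrightarrow \, \U(G \times G^{\op}) ,
\]
and $\kappa(g)s = g \cdot s \cdot g^{-1}$ for $g \in G$. A \emph{cocycle} is a map $c$ from $G$ to a left $G$-module such that $c(gh) = c(g) + gc(h)$, and we write $Z^{1}(G,\cdot)$ for the set of cocycles. We will use the formula
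\begin{equation}\label{eq:betti}
	\bone(G) \, = \, \dim H^{1}(G,\U(G)) \, = \, \dim Z^{1}(G,\U(G)) - 1 + \dim \U(G)^{G} ,
\end{equation}
where $G$ acts by left multiplication; see~\cite[Theorem~2.2]{PetersonThom}.

\begin{prop}\label{proposition:extension} For every cocycle $c \colon G \to \vN(G)$, there exists a derivation $\delta \colon \cc_{K}(G) \to \U(G \times G^{\op})$ such that $\delta(g) = \kappa(c(g)) \cdot g$ for all $g \in G$. \end{prop}

\begin{proof} By the cocycle identity, the formula defines a derivation $\delta$ of $K[G]$ with values in $\vN(G \times G^{\op})$. In view of~\eqref{eq:dominion}, Lemma~\ref{lemma:zigzag}(\ref{zigzag.3}) and Lemma~\ref{lemma:basic}(\ref{basic.3}), it suffices to verify~\eqref{eq:first.order} for $X \in \M_{m \times n}(K[G])$ and $\alpha,\gamma$ over $\U(G)$. Let $p \in \M_{n}(\vN(G))$ and $q \in \M_{m}(\vN(G))$ be the orthogonal projections onto the kernels of $X$ and $X^{\ast}$, respectively. If $\alpha X = 0$ and $X\gamma = 0$, then $\alpha = \alpha q$ and $\gamma = p\gamma$. So we need only show that
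\begin{equation}\label{eq:compression}
	q \cdot \delta(X) \cdot p \, = \, 0 .
\end{equation}

Let $P$ be the rank-one projection of $\ell^{2}(G)$ onto the basis vector at the neutral element. The assignment $(g,h) \mapsto gPh$ extends to a unitary $\Theta$ from $\ell^{2}(G \times G^{\op})$ onto the space of Hilbert--Schmidt operators on $\ell^{2}(G)$. Regarding $\vN(G \times G^{\op})$ as a subspace of $\ell^{2}(G \times G^{\op})$, we have
\[
	\Theta(a \cdot s \cdot b) \, = \, a\Theta(s)b \qquad (a,b \in \vN(G), \ s \in \vN(G \times G^{\op})) .
\]
Indeed, this holds for $a,b \in G$ and follows in general by normality. For a bounded function $\xi$ on $G$, let $m_{\xi}$ denote the multiplication operator. Since $\Theta(\kappa(x)) = xPx^{-1}$ for $x \in G$, we get $\Theta(\kappa(\xi)) = m_{\xi}$ for $\xi \in \vN(G) \subseteq \ell^{2}(G)$. Hence
\[
	\Theta(\delta(g)) \, = \, m_{c(g)}\,g \qquad (g \in G) .
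\]

Define $f \colon G \to \C$ by $f(x) \defeq c(x)(x)$. Evaluating $c(x) = c(g) + gc(g^{-1}x)$ at $x$ gives
\[
	c(g)(x) \, = \, f(x) - f(g^{-1}x) \qquad (g,x \in G) .
\]
Let $f_{k}$ be the composition of $f$ with the nearest-point projection onto the closed disc of radius $k$, and put $c_{k}(g)(x) \defeq f_{k}(x) - f_{k}(g^{-1}x)$. That projection is $1$-Lipschitz, so $\lvert c_{k}(g) \rvert \leq \lvert c(g) \rvert$ pointwise. By dominated convergence, $c_{k}(g) \to c(g)$ in $\ell^{2}(G)$. Therefore
\[
	m_{f_{k}}g - g\,m_{f_{k}} \, = \, m_{c_{k}(g)}\,g \, \longrightarrow \, \Theta(\delta(g)) \qquad (k \to \infty)
\]
in the Hilbert--Schmidt norm. Let $m_{f_{k}}$ act diagonally on $\ell^{2}(G)^{m}$ and $\ell^{2}(G)^{n}$. As $m_{f_{k}}$ is bounded, $Xp = 0$ and $qX=0$, we conclude that
\[
	\Theta(q \cdot \delta(X) \cdot p) \, = \, \lim\nolimits_{k \to \infty} q\,(m_{f_{k}}X - Xm_{f_{k}})\,p \, = \, 0 .
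\]
This proves~\eqref{eq:compression}. \end{proof}

\begin{thm}\label{theorem:computation} If $G$ is a countable ICC group, then
\[
	\beta(\cc_{K}(G),\U(G \times G^{\op})) \, = \, \bone(G) .
\] \end{thm}

\begin{proof} Let $R \defeq \cc_{K}(G)$ and $S \defeq \U(G \times G^{\op})$, and let $G$ act on $S$ through $\kappa$. By~\eqref{eq:dominion}, Lemma~\ref{lemma:zigzag}(\ref{zigzag.3}) and Lemma~\ref{lemma:basic}(\ref{basic.3}), a derivation $R \to S$ is determined by its values on $G$. So $H^{0}(R,S) = S^{G}$, and the $S$-linear map
\[
	\Der(R,S) \, \longrightarrow \, Z^{1}(G,S), \quad \delta \, \longmapsto \, \bigl( g \mapsto \delta(g) \cdot g^{-1} \bigr)
\]
is injective. Since $\kappa$ preserves ranks, Lemma~\ref{lemma:dimension} applied to the trivial $K[G]$-module and to the augmentation ideal gives
\[
	\dim S^{G} = \dim \U(G)^{G}, \qquad \dim Z^{1}(G,S) = \dim Z^{1}(G,\U(G)) .
\]
Comparing~\eqref{eq:euler} with~\eqref{eq:betti}, we see that it remains to prove $\dim \Der(R,S) \geq \dim Z^{1}(G,\U(G))$.

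Let $c_{1},\ldots,c_{l} \in Z^{1}(G,\U(G))$, $g_{1},\ldots,g_{q} \in G$ and $\epsilon > 0$. For every $a \in \U(G)$, there are projections $p \in \vN(G)$ of trace arbitrarily close to $1$ with $ap \in \vN(G)$. As $G$ is countable, a countable intersection of such projections yields a single $p$ with $\rk(1-p) \leq \epsilon$ and $c_{j}(g)p \in \vN(G)$ for all $j$ and all $g \in G$. Let $\delta_{j} \in \Der(R,S)$ be the derivation that Proposition~\ref{proposition:extension} associates with the cocycle $g \mapsto c_{j}(g)p$. The matrix $(\delta_{j}(g_{i}))_{i,j}$ arises from $(\kappa(c_{j}(g_{i})p))_{i,j}$ by multiplying the rows from the left by units. Hence, by~\eqref{eq:der},
\[
	\dim \Der(R,S) \, \geq \, \rk_{G}\bigl( c_{j}(g_{i})p \bigr)_{i,j} \, \geq \, \rk_{G}\bigl( c_{j}(g_{i}) \bigr)_{i,j} - l\epsilon .
\]
Now let $\epsilon \to 0$, and apply~\eqref{eq:dimension} to the augmentation ideal with its generators $g-1$. \end{proof}

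\section{Invariance}\label{section:invariance}

Theorem~\ref{theorem:computation} does not yet provide an invariant of the ring $\cc_{K}(G)$, since the coefficient ring was built from $G$. In this section we remove that dependence for sofic groups.

A \emph{sofic approximation} of a group $G$ consists of an ultrafilter $\F$ on a set $I$ and maps $\sigma_{i} \colon G \to \Sym(n_{i})$ $(i \in I)$ with the following two properties. For all $g,h \in G$, the proportion of points at which $\sigma_{i}(gh)$ and $\sigma_{i}(g)\sigma_{i}(h)$ differ tends to $0$ along $\F$. For all $g \ne 1$, the proportion of fixed points of $\sigma_{i}(g)$ tends to $0$ along $\F$. A group is \emph{sofic} if it has a sofic approximation. We extend $\sigma_{i}$ linearly to a map $K[G] \to \M_{n_{i}}(K)$, which we apply to matrices entrywise. The case $K = \Q$ of the following theorem is due to Elek and Szab\'o~\cite{ElekSzabo}.

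\begin{thm}[{\cite[Theorem~1.3]{Jaikin}}]\label{theorem:jaikin} For every sofic approximation of a countable group $G$ and every matrix $X$ over $K[G]$,
\[
	\lim\nolimits_{i \to \F} \tfrac{1}{n_{i}} \rank \sigma_{i}(X) \, = \, \rk_{G}(X) .
\] \end{thm}

The theorem is stated in~\cite{Jaikin} for sequences and finitely generated groups. The form above follows by passing to the subgroup generated by the support of $X$ and extracting a sequence.

Let $\Lambda$ be a countable sofic ICC group with a fixed sofic approximation. The maps $\sigma_{i}$ induce a homomorphism $K[\Lambda] \to \prod_{i \to \F}\M_{n_{i}}(K)$, which preserves ranks by Theorem~\ref{theorem:jaikin}. By~\eqref{eq:dominion}, Lemma~\ref{lemma:zigzag}(\ref{zigzag.2}) and completeness, it extends to a $K$-algebra homomorphism
\[
	\phi \colon \, \cc_{K}(\Lambda) \, \longrightarrow \, \prod\nolimits_{i \to \F} \M_{n_{i}}(K) .
\]
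For $a \in \cc_{K}(\Lambda)$, let $(\phi_{i}(a))_{i \in I}$ denote a representative of $\phi(a)$.

\begin{prop}\label{proposition:tensor} Let $G$ be a countable sofic ICC group. For all $a_{1},\ldots,a_{l} \in \cc_{K}(\Lambda)$ and all matrices $Y_{1},\ldots,Y_{l}$ of equal size over $\cc_{K}(G)$,
\[
	\rk_{\Lambda \times G}\Bigl( \sum\nolimits_{k} a_{k} \otimes Y_{k} \Bigr) \, = \, \lim\nolimits_{i \to \F} \tfrac{1}{n_{i}} \rk_{G}\Bigl( \sum\nolimits_{k} \phi_{i}(a_{k}) \otimes Y_{k} \Bigr) .
\] \end{prop}

\begin{proof} The ring $\prod_{i \to \F}\M_{n_{i}}(\cc_{K}(G))$ contains $\prod_{i \to \F}\M_{n_{i}}(K)$ and a diagonal copy of $\cc_{K}(G)$, and these commute. The right-hand side is the pull-back of its rank function to $\cc_{K}(\Lambda) \otimes \cc_{K}(G)$. So both sides are Sylvester rank functions on this algebra. Both assign to $a \otimes b$ a value of at most $\min\{\rk(a),\rk(b)\}$, and hence depend continuously on the $a_{k}$ and on the entries of the $Y_{k}$. It thus suffices to compare them on $\reg_{K}(\Lambda) \otimes \reg_{K}(G)$.

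By~\eqref{eq:dominion}, the elements $a \otimes 1$ and $1 \otimes b$ of the latter algebra are values of zigzags over $K[\Lambda] \otimes K[G] = K[\Lambda \times G]$. As the values of zigzags form a subring, Lemma~\ref{lemma:zigzag}(\ref{zigzag.1}) reduces the claim to matrices $X = \sum_{k} a_{k} \otimes Y_{k}$ with $a_{k} \in \Lambda$ and $Y_{k}$ over $K[G]$.

Let $\tau_{j} \colon G \to \Sym(m_{j})$ be a sofic approximation of $G$ along an ultrafilter $\F'$. By Theorem~\ref{theorem:jaikin} for $G$, the right-hand side equals
\[
	\lim\nolimits_{i \to \F} \lim\nolimits_{j \to \F'} \tfrac{1}{n_{i}m_{j}} \rank\Bigl( \sum\nolimits_{k} \sigma_{i}(a_{k}) \otimes \tau_{j}(Y_{k}) \Bigr) .
\]
The iterated limit is the limit along an ultrafilter on the set of pairs $(i,j)$, and along this ultrafilter the maps $\sigma_{i} \times \tau_{j}$ form a sofic approximation of $\Lambda \times G$. By Theorem~\ref{theorem:jaikin} for $\Lambda \times G$, the limit is $\rk_{\Lambda \times G}(X)$. \end{proof}

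The right-hand side in Proposition~\ref{proposition:tensor} involves $G$ only through the algebra $\cc_{K}(G)$. This has the following consequence.

\begin{cor}\label{corollary:tensor} Let $\Lambda,G,H$ be countable sofic ICC groups, let $e \in \cc_{K}(G)$ and $f \in \cc_{K}(H)$ be non-zero idempotents, and let $\theta \colon e\cc_{K}(G)e \to f\cc_{K}(H)f$ be a $K$-algebra isomorphism. For every matrix $X$ over $\cc_{K}(\Lambda) \otimes e\cc_{K}(G)e$,
\[
	\frac{\rk_{\Lambda \times G}(X)}{\rk(e)} \, = \, \frac{\rk_{\Lambda \times H}(({\id} \otimes \theta)(X))}{\rk(f)} .
\] \end{cor}

\begin{proof} By Remark~\ref{remark:facts}(\ref{facts.3}) and~(\ref{facts.4}), we have $\rk_{G}(Y)/\rk(e) = \rk_{H}(\theta(Y))/\rk(f)$ for every matrix $Y$ over $e\cc_{K}(G)e$. Write $X = \sum_{k} a_{k} \otimes Y_{k}$ and take $Y = \sum_{k} \phi_{i}(a_{k}) \otimes Y_{k}$. As $\theta$ is $K$-linear, $\theta(Y) = \sum_{k} \phi_{i}(a_{k}) \otimes \theta(Y_{k})$. Now apply Proposition~\ref{proposition:tensor} to $G$ and to $H$, with the same $\phi$. \end{proof}

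\begin{thm}\label{theorem:invariance} Let $G,H$ be countable sofic ICC groups, and let $e \in \cc_{K}(G)$ and $f \in \cc_{K}(H)$ be non-zero idempotents. If the rings $e\cc_{K}(G)e$ and $f\cc_{K}(H)f$ are isomorphic, then $\bone(G)/\rk(e)^{2} = \bone(H)/\rk(f)^{2}$. \end{thm}

\begin{proof} Let $P \defeq e\cc_{K}(G)e$ and $Q \defeq f\cc_{K}(H)f$, and let $\theta \colon P \to Q$ be a ring isomorphism. We first arrange that $\theta$ is $K$-linear, which is automatic for $K = \Q$. If $K = \C$, then $P$ and $Q$ have centers $\C e$ and $\C f$, so $\theta$ is semilinear with respect to some field automorphism $\omega$ of $\C$. Applying $\omega$ to the coefficients gives an automorphism of $\C[H]$. It preserves $\rk_{H}$ by Theorem~\ref{theorem:jaikin}, since $\omega$ preserves the ranks of complex matrices and fixes permutation matrices. By Lemma~\ref{lemma:zigzag}(\ref{zigzag.2}) and continuity, it extends to an endomorphism $\tilde{\omega}$ of $\cc_{\C}(H)$. The same applies to $\omega^{-1}$, and uniqueness of extensions shows that $\tilde{\omega}$ is an automorphism. We replace $\theta$ by $\tilde{\omega}^{-1} \circ \theta$, and $f$ by the idempotent $\tilde{\omega}^{-1}(f)$, which has the same rank.

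Let $S_{P}$ and $S_{Q}$ be the corners of $\U(G \times G^{\op})$ and $\U(H \times H^{\op})$ at $e \otimes e$ and $f \otimes f$, respectively. By Proposition~\ref{proposition:corner} and Theorem~\ref{theorem:computation},
\[
	\beta(P,S_{P}) = \bone(G)/\rk(e)^{2}, \qquad \beta(Q,S_{Q}) = \bone(H)/\rk(f)^{2} .
\]
Let $X$ be a matrix over $P \otimes P^{\op}$. We apply Corollary~\ref{corollary:tensor} first with $\Lambda = G$ to the isomorphism $\theta \colon P^{\op} \to Q^{\op}$, and then, interchanging the tensor factors, with $\Lambda = H^{\op}$ to $\theta \colon P \to Q$. This gives
\[
	\frac{\rk_{G \times G^{\op}}(X)}{\rk(e)^{2}} \, = \, \frac{\rk_{G \times H^{\op}}(({\id} \otimes \theta)(X))}{\rk(e)\rk(f)} \, = \, \frac{\rk_{H \times H^{\op}}((\theta \otimes \theta)(X))}{\rk(f)^{2}} .
\]
By Lemma~\ref{lemma:basic}(\ref{basic.2}), the outer terms are the ranks of $X$ in $S_{P}$ and of $(\theta \otimes \theta)(X)$ in $S_{Q}$. Thus, if $S_{Q}$ is regarded as a coefficient ring for $P$ via $\theta$, then $S_{P}$ and $S_{Q}$ induce the same Sylvester rank function on $P \otimes P^{\op}$. By Lemma~\ref{lemma:basic}(\ref{basic.1}), we conclude that $\beta(P,S_{P}) = \beta(Q,S_{Q})$. \end{proof}

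\begin{cor}\label{corollary:groups} \begin{enumerate}
	\item If $G$ is a countable sofic ICC group with $0<\bone(G)<\infty$, then $e\cc_{K}(G)e \not\cong \cc_{K}(G)$ for every idempotent $e \ne 1$.
	\item For $2 \leq n \leq \infty$, let $G_{n}$ be the free product of $n$ copies of $\bigoplus_{\N}\mathbb{Z}/2\mathbb{Z}$. The rings $\cc_{K}(G_{n})$ are non-discrete and pairwise non-isomorphic.
\end{enumerate} \end{cor}

\begin{proof} The first assertion is immediate from Theorem~\ref{theorem:invariance}. The group $G_{n}$ is ICC and residually finite, hence sofic, and $\bone(G_{n}) = n-1$ because the free factors are infinite and amenable (see~\cite{Lueck}). Averaging over finite subgroups produces idempotents of rank $2^{-k}$ for all $k$, so $\cc_{K}(G_{n})$ is non-discrete. Now Theorem~\ref{theorem:invariance} applies. \end{proof}

\section{Free continuous rings}\label{section:free}

In this section $K$ is an arbitrary field. We construct the rings of Theorem~B and show that, for them, the invariant takes the same value on all coefficient rings.

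A square matrix of size $n$ is \emph{full} if it is not a product of an $n \times (n-1)$ and an $(n-1) \times n$ matrix. We need the following classical results of Amitsur and Cohn about the free algebra $K\langle X \rangle$ on a finite set $X$.

\begin{thm}[\cite{Amitsur,CohnSkew}]\label{theorem:cohn} \begin{enumerate}
	\item\label{cohn.1} The $K$-algebra obtained from $K\langle X \rangle$ by universally inverting all full matrices is a skew field $D(X)$. If $\lvert X \rvert \ne 1$, then its center is $K$.
	\item\label{cohn.2} A square matrix over $K\langle X \rangle$ is full if and only if it becomes invertible under some $K$-algebra homomorphism $K\langle X \rangle \to \M_{n}(K)$, $n \geq 1$.
\end{enumerate} \end{thm}

Item~(\ref{cohn.2}) is often stated for generic matrices. The form above follows by specializing these over a finite extension $K'$ of $K$ and embedding $K'$ into a matrix algebra over $K$.

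Let $t \in [0,\infty]$. For $k \in \N$, put $m_{k} \defeq \lfloor 4^{k}t \rfloor$ if $t<\infty$, and $m_{k} \defeq 5^{k}$ if $t = \infty$. Then $m_{k+1} \geq 4m_{k}$ and $4^{-k}m_{k} \to t$. Choose sets $X_{k}$ of cardinality $m_{k}$ and injections
\[
	X_{k} \times \{ 1,2 \}^{2} \, \longrightarrow \, X_{k+1}, \quad (x,i,j) \, \longmapsto \, x_{ij} ,
\]
and let $D_{k} \defeq D(X_{k})$. The homomorphism
\[
	\iota_{k} \colon \, K\langle X_{k} \rangle \, \longrightarrow \, \M_{2}(K\langle X_{k+1} \rangle), \quad x \, \longmapsto \, \begin{pmatrix} x_{11} & x_{12} \\ x_{21} & x_{22} \end{pmatrix}
\]
sends full matrices to matrices that are full over $K\langle X_{k+1} \rangle$. Indeed, suppose that $\eta \colon K\langle X_{k} \rangle \to \M_{n}(K)$ inverts a matrix $Y$. Then $\iota_{k}(Y)$ is inverted by the homomorphism that sends $x_{11}$ and $x_{22}$ to $\eta(x)$ for each $x \in X_{k}$, and all other variables to $0$. So $\iota_{k}$ extends to an embedding $D_{k} \to \M_{2}(D_{k+1})$. Applying it entrywise, we obtain inclusions
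\[
	L_{k} \, \defeq \, \M_{2^{k}}(D_{k}) \, \subseteq \, \M_{2^{k+1}}(D_{k+1}) \, = \, L_{k+1} ,
\]
which preserve the normalized rank and map $\M_{2^{k}}(K)$ into $\M_{2^{k+1}}(K)$.

\begin{definition} Let $\free_{K}(t)$ be the rank completion of the regular ring $L \defeq \bigcup_{k} L_{k}$. \end{definition}

Note that $\free_{K}(0) = \M_{\infty}(K)$. The center is computed with the help of a standard piece of linear algebra.

\begin{lem}\label{lemma:almost.central} Let $D$ be a skew field, $a \in \M_{n}(D)$ and $r \geq 0$ with $n \geq 2r+2$. If $\rank(ab-ba) \leq r$ for all $b \in \M_{n}(D)$, then $\rank(a-\lambda) \leq 4r$ for some $\lambda \in \cent(D)$. \end{lem}

\begin{proof} Choose $s$ maximal such that there are $v_{1},\ldots,v_{s}$ in the right vector space $D^{n}$ with $v_{1},\ldots,v_{s},av_{1},\ldots,av_{s}$ linearly independent, and let $W$ be the span of these $2s$ vectors. There is $b$ with $bv_{i} = 0$ and $bav_{i} = v_{i}$ for all $i$. Then $(ba-ab)v_{i} = v_{i}$, so $s \leq r$. Let $V$ be a complement of $W$. By maximality, $av \in W + vD$ for all $v \in V$. So every non-zero vector is an eigenvector of the compression of $a$ to $V$ along $W$. As $\dim V \geq 2$, this compression is a central scalar $\lambda$. Thus $(a-\lambda)V \subseteq W$, and $\rank(a-\lambda) \leq 4s$. \end{proof}

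\begin{prop}\label{proposition:free.ring} The ring $\free_{K}(t)$ is a non-discrete irreducible, continuous ring with center $K$. It is separable if $K$ is countable, and it admits a coefficient ring. \end{prop}

\begin{proof} By Remark~\ref{remark:facts}(\ref{facts.2}), the ring $R \defeq \free_{K}(t)$ is continuous. It has elements of rank $2^{-k}$ for all $k$, and $L$ is countable if $K$ is. Let $z \in \cent(R)$ and $0<\epsilon<\tfrac{1}{8}$. Choose $k \geq 2$ with $m_{k} \ne 1$ and $a \in L_{k}$ with $\rk(z-a) \leq \epsilon$. Then $\rk(ab-ba) \leq 2\epsilon$ for all $b \in L_{k}$. By Lemma~\ref{lemma:almost.central} and Theorem~\ref{theorem:cohn}(\ref{cohn.1}), there is $\lambda \in K$ with $\rk(z-\lambda) \leq 9\epsilon$. As $K$ is closed in $R$, it follows that $z \in K$. So $\cent(R) = K$, and $R$ is irreducible.

To construct a coefficient ring, fix $k$ and let $I$ be the directed set of finite sets of full matrices over $K\langle X_{k} \rangle$. Direct sums of full matrices are full. Hence, for each $i \in I$, there is a homomorphism $K\langle X_{k} \rangle \to \M_{n_{i}}(K)$ inverting all members of $i$. If $\F$ is an ultrafilter on $I$ containing all final segments, then the induced homomorphism to $\prod_{i \to \F}\M_{n_{i}}(K)$ extends to $D_{k}$. Therefore,
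\[
	S_{k} \, \defeq \, \prod\nolimits_{i \to \F} \M_{2^{k}n_{i}}(R^{\op})
\]
receives commuting $K$-algebra homomorphisms from $L_{k}$ and $R^{\op}$. A non-principal metric ultraproduct $S$ of the rings $S_{k}$ then receives commuting homomorphisms from $L$ and $R^{\op}$. The first of these is isometric by Remark~\ref{remark:facts}(\ref{facts.3}) applied to each $L_{k}$, so it extends to $R$. \end{proof}

\begin{prop}\label{proposition:free.betti} If $S$ is any coefficient ring for $\free_{K}(t)$, then $\beta(\free_{K}(t),S) = t$. \end{prop}

\begin{proof} Fix $k$. Let $(e_{ij})$ be the standard matrix units of $L_{k}$, identify $D_{k}$ with $e_{11}L_{k}e_{11}$, and put $E_{k} \defeq \pi(e_{11} \otimes e_{11})$. Let $Z_{k}$ be the module of derivations $L_{k} \to S$ that vanish on $\M_{2^{k}}(K)$. Restriction is an isomorphism $Z_{k} \to \Der(D_{k},E_{k}S)$, whose inverse sends $\delta$ to the derivation
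\[
	a \, \longmapsto \, \sum\nolimits_{i,j} e_{i1} \cdot \delta(e_{1i}ae_{j1}) \cdot e_{1j} .
\]
Derivations $D_{k} \to E_{k}S$ correspond to $K$-algebra sections of the square-zero extension $D_{k} \ltimes E_{k}S \to D_{k}$. A matrix over this extension is invertible as soon as its image over $D_{k}$ is. Hence, by Theorem~\ref{theorem:cohn}(\ref{cohn.1}), the values of such a derivation on $X_{k}$ can be prescribed freely, and they determine it. Thus $Z_{k} \cong (E_{k}S)^{m_{k}}$, which has dimension $4^{-k}m_{k}$. By Lemma~\ref{lemma:basic}(\ref{basic.4}), every derivation $L_{k} \to S$ is the sum of an inner derivation and a member of $Z_{k}$, and
\[
	\dim \Der(L_{k},S) \, = \, \dim Z_{k} + \dim \Der(\M_{2^{k}}(K),S) \, = \, 1 + 4^{-k}(m_{k}-1) .
\]

We claim that the restriction map $\Der(L_{k+1},S) \to \Der(L_{k},S)$ is surjective. Inner derivations extend, so let $\delta \in Z_{k}$. Let $f_{ij}$ $(1 \leq i,j \leq 2)$ be the standard matrix units of $L_{k+1}$ lying in the corner at $e_{11}$. Under our identifications, $x = \sum_{i,j} f_{i1}x_{ij}f_{1j}$ for all $x \in X_{k}$. Choose $\delta' \in Z_{k+1}$ with
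\[
	\delta'(x_{ij}) \, = \, f_{1i} \cdot \delta(x) \cdot f_{j1} \, \in \, E_{k+1}S \qquad (x \in X_{k}, \ 1 \leq i,j \leq 2) .
\]
Then $\delta'(x) = \sum_{i,j} f_{ii} \cdot \delta(x) \cdot f_{jj} = \delta(x)$ for all $x \in X_{k}$. As the restriction of $\delta'$ to $L_{k}$ lies in $Z_{k}$, it equals $\delta$. This proves the claim.

Consequently, $\Der(L,S)$ maps onto each $\Der(L_{k},S)$. Since every finite subset of $L$ lies in some $L_{k}$, formula~\eqref{eq:der} yields
\[
	\dim \Der(L,S) \, = \, \sup\nolimits_{k} \dim \Der(L_{k},S) \, = \, \lim\nolimits_{k \to \infty} \bigl( 1 + 4^{-k}(m_{k}-1) \bigr) \, = \, 1+t .
\]
The assertion now follows from~\eqref{eq:euler} and Lemma~\ref{lemma:basic}(\ref{basic.3}) and~(\ref{basic.4}). \end{proof}

\begin{thm}\label{theorem:free} Let $s,t \in [0,\infty]$ and let $e \in \free_{K}(s)$ be a non-zero idempotent. If the ring $e\free_{K}(s)e$ is isomorphic or anti-isomorphic to $\free_{K}(t)$, then $t = s/\rk(e)^{2}$. \end{thm}

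\begin{proof} Both rings have center $K$, so the given map is semilinear with respect to an automorphism $\omega$ of $K$. Applying $\omega$ to coefficients preserves fullness and commutes with the maps $\iota_{k}$. It therefore defines an $\omega$-semilinear automorphism of $\free_{K}(t)$, and we may assume that the given map is $K$-linear.

By Propositions~\ref{proposition:free.ring}, \ref{proposition:free.betti} and~\ref{proposition:corner}, there is a coefficient ring $S$ for $P \defeq e\free_{K}(s)e$ with $\beta(P,S) = s/\rk(e)^{2}$. Interchanging the tensor factors makes $S$ a coefficient ring for $P^{\op}$ with the same derivations and inner derivations. In either case, $S$ becomes a coefficient ring for $\free_{K}(t)$ with $\beta(\free_{K}(t),S) = s/\rk(e)^{2}$. By Proposition~\ref{proposition:free.betti}, this number equals $t$. \end{proof}

\section{Unit groups}\label{section:units}

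It remains to draw the consequences for unit groups. In characteristic different from two, the reconstruction of a continuous geometry from the unit group goes back to Ehrlich~\cite{Ehrlich}. To cover all characteristics, we use the following part of a theorem of Golubchik.

\begin{thm}[\cite{Golubchik}]\label{theorem:golubchik} Let $A,B$ be rings and $m,n \geq 4$. If $\GL_{m}(A) \cong \GL_{n}(B)$, then there are central idempotents $e \in \M_{m}(A)$ and $f \in \M_{n}(B)$ such that $e\M_{m}(A)$ is isomorphic to $f\M_{n}(B)$ and $(1-e)\M_{m}(A)$ is anti-isomorphic to $(1-f)\M_{n}(B)$. \end{thm}

A non-discrete irreducible, continuous ring is a ring of $4 \times 4$ matrices and has only trivial central idempotents. So two such rings with isomorphic unit groups are isomorphic or anti-isomorphic.

The invariant is also visible in the topological group $\GL(R)$ directly.

\begin{prop}\label{proposition:generators} Let $R$ be a non-discrete irreducible, continuous $K$-algebra with a coefficient ring $S$. If $g_{1},\ldots,g_{q}$ generate a dense subgroup of $\GL(R)$, then $q \geq \beta(R,S)+1$. \end{prop}

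\begin{proof} Suppose that $\delta \in \Der(R,S)$ vanishes on $g_{1},\ldots,g_{q}$. Then $\delta$ vanishes on the subgroup they generate, and hence on $\GL(R)$ by Lemma~\ref{lemma:basic}(\ref{basic.3}). Write $R$ as a ring of $2 \times 2$ matrices. Each matrix $x$ supported in a single off-diagonal entry is the difference of the units $1+x$ and $1$, and these matrices generate the ring $R$. So $\delta = 0$. This shows that $\Der(R,S)$ embeds into $S^{q}$. By~\eqref{eq:euler} and Lemma~\ref{lemma:basic}(\ref{basic.4}), we get $\beta(R,S)+1 = \dim \Der(R,S) \leq q$. \end{proof}

\begin{thm}\label{theorem:units} \begin{enumerate}
	\item Let $K \in \{\Q,\C\}$ and let $G,H$ be countable sofic ICC groups such that $\cc_{K}(G)$ and $\cc_{K}(H)$ are non-discrete. If $\GL(\cc_{K}(G)) \cong \GL(\cc_{K}(H))$, then $\bone(G) = \bone(H)$.
	\item For every field $K$, if $\GL(\free_{K}(s)) \cong \GL(\free_{K}(t))$, then $s=t$.
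	\item Every dense subgroup of $\GL(\free_{K}(t))$ requires at least $t+1$ generators. If $K \in \{\Q,\C\}$ and $G$ is a countable ICC group with $\cc_{K}(G)$ non-discrete, then every dense subgroup of $\GL(\cc_{K}(G))$ requires at least $\bone(G)+1$ generators.
\end{enumerate} \end{thm}

\begin{proof} (1) Since $\cc_{K}(H)^{\op} \cong \cc_{K}(H)$, Theorem~\ref{theorem:golubchik} gives $\cc_{K}(G) \cong \cc_{K}(H)$. Now apply Theorem~\ref{theorem:invariance}.

(2) Combine Theorem~\ref{theorem:golubchik} with Theorem~\ref{theorem:free} for $e=1$.

(3) Apply Proposition~\ref{proposition:generators}, together with Propositions~\ref{proposition:free.ring} and~\ref{proposition:free.betti} in the first case and Theorem~\ref{theorem:computation} in the second. \end{proof}

\end{document}
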